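\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\DeclareMathOperator{\Cdim}{C.dim}
\DeclareMathOperator{\ARC}{ARC.dim}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathcal{K}}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title{Feigenbaum Julia sets have conformal dimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Julia set of every infinitely renormalizable quadratic polynomial of bounded type has conformal dimension one, although its Ahlfors-regular conformal dimension is two. In particular, there are Julia sets of positive area with conformal dimension one.

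The proof rests on a criterion for conformal dimension one that requires neither self-similarity nor porosity. We also show that the analogous statement for Kleinian groups is false: the limit set of a singly degenerate surface group of bounded geometry has conformal dimension greater than one.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Conformal dimension is the part of the Hausdorff dimension that no quasi-symmetric change of metric can remove. It is known to equal one for several classes of expanding rational maps, and in those cases every small piece of the Julia set resembles a piece of definite size. Feigenbaum maps are the classical examples where this resemblance fails. Their Julia sets fill the plane when magnified at the critical point, and some of them have positive area. In this paper, we show that their conformal dimension is nevertheless as small as it can be.

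\begin{theorem}\label{theorem:main}
Let $f$ be an infinitely renormalizable quadratic polynomial of bounded type, with Julia set $J_f$. Then
\[
\Cdim(J_f)=1\qquad\text{and}\qquad \ARC(J_f)=2.
\]
\end{theorem}

The new statement is the first equality. The second follows quickly from McMullen's hairiness theorem. Theorem \ref{theorem:main} applies to the period-doubling Feigenbaum polynomial. It also applies to the maps of Avila and Lyubich \cite{AL22}, whose Julia sets have positive area.

\begin{corollary}\label{coro:area}
There is a quadratic Julia set of positive area that is quasi-symmetric to metric spaces of Hausdorff dimension arbitrarily close to one.
\end{corollary}

Quasi-conformal maps of the plane preserve positivity of area, so these spaces cannot be obtained by deforming the plane. We now explain the terms above and the context of the results.

\subsection*{Feigenbaum maps}
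Let $f(z)=z^2+c$ be infinitely renormalizable, and let $1=p_0<p_1<p_2<\cdots$ be the periods of its successive simple renormalizations. The map is of \emph{bounded type}, or a \emph{Feigenbaum map}, if $\sup p_{n+1}/p_n<\infty$. Both primitive and satellite renormalizations are allowed. It has \emph{a priori bounds} if the renormalizations have quadratic-like representatives with moduli bounded away from zero.

Every Feigenbaum map has a priori bounds. This is due to Sullivan for real maps \cite{Sul}, to Kahn for primitive combinatorics \cite{Kahn}, and to Dudko and Lyubich in general \cite{DL}. We use only the bounds and their standard consequences, which are listed in Section \ref{sec:bounds}.

\subsection*{Conformal dimension}
A homeomorphism $\Phi$ between metric spaces is \emph{quasi-symmetric} if there is a homeomorphism $\eta$ of $[0,\infty)$ with
\[
\frac{d(\Phi(x),\Phi(y))}{d(\Phi(x),\Phi(z))}\le \eta\left(\frac{d(x,y)}{d(x,z)}\right)
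\]
for all distinct $x,y,z$. The \emph{conformal dimension} $\Cdim(X)$, introduced by Pansu \cite{Pan}, is the infimum of the Hausdorff dimensions of the quasi-symmetric images of $X$. Restricting to Ahlfors-regular images gives $\ARC(X)$. A non-degenerate planar continuum satisfies $1\le \Cdim(X)\le\ARC(X)\le 2$; see \cite{Hei,MT}.

\subsection*{Earlier computations}
Park \cite{Park} proved that a hyperbolic post-critically finite rational map has $\ARC(J_f)=1$ exactly when it is a crochet map. Carrasco showed that connected Julia sets of semi-hyperbolic polynomials have $\ARC(J_f)=1$, and Kinneberg extended this to connected boundaries of John domains; see \cite{Car14,Kin}. Eriksson-Bique \cite{EB} proved that $\Cdim=\ARC$ for connected, locally connected, quasiself-similar compact spaces.

The first three results bound $\Cdim$ through $\ARC$, and Theorem \ref{theorem:main} shows that this route is closed for Feigenbaum maps. Kinneberg \cite{Kin} constructed a planar set with $\ARC=2$ whose Hausdorff dimension is already one. Romney \cite{Rom} showed that a quasi-symmetric map can compress a subset of full measure in a square to small dimension. In Corollary \ref{coro:area} the compact set is prescribed, and all of it has to be compressed.

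\subsection*{Sullivan's dictionary}
Feigenbaum maps correspond to degenerate surface groups of bounded geometry, with the level of renormalization playing the role of depth in the convex core \cite{McM96}. On both sides the fractal is a dendrite whose magnifications can fill the plane. Our second main result is that conformal dimension tells the two sides apart.

\begin{theorem}\label{theorem:Klein}
Let $G$ be a singly degenerate Kleinian group isomorphic to the fundamental group of a closed orientable surface. Suppose that the injectivity radius of $\mathbb{H}^3/G$ is bounded away from zero. Then the limit set $\Lambda$ of $G$ satisfies $\Cdim(\Lambda)>1$.
\end{theorem}

The difference lies in the arcs. Every arc of a Feigenbaum Julia set contains preperiodic points, near which the level of renormalization stays bounded. The limit set $\Lambda$ contains arcs all of whose points go deep into the convex core at linear speed.

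\subsection*{Proof of Theorem \ref{theorem:main}}
We give each small disk a \emph{depth}: roughly, the lowest level of renormalization to which the dynamics can enlarge it with bounded distortion. Depth increases at a bounded rate when we pass to smaller disks. We show that a curve crossing a disk either passes through a disk of much lower depth, or passes very near one of finitely many preperiodic points.

We then build a metric in which curves receive their length from these two kinds of places, while everything else is shrunk. Disks of the first kind are numerous, but depth is non-negative and cannot keep dropping. Disks of the second kind may increase the depth, but their total contribution is small. An exponential function of the depth balances the two effects.

Building quasi-symmetric metrics from weights on nets goes back to Keith and Kleiner and to Carrasco \cite{Car13}. Eriksson-Bique \cite{EB} used admissible families of disks of different sizes. Miller and Tian \cite{MiT} used weights of Carrasco's type to bound a Hausdorff dimension in a setting without self-similarity. The new ingredient here is the use of depth as a potential.

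\begin{center}
\begin{tabular}{ll}
A criterion for conformal dimension one & Section \ref{sec:criterion}\\
Expansion and cut points of Feigenbaum maps & Section \ref{sec:geometry}\\
The depth function and Theorem \ref{theorem:main} & Section \ref{sec:proof}\\
Degenerate groups and Theorem \ref{theorem:Klein} & Section \ref{sec:Klein}
\end{tabular}
\end{center}

We write $D(x,r)$ for an open Euclidean disk, and $\frac12D$ for the disk concentric with $D$ of half the radius. The symbols $\lesssim$ and $\asymp$ denote inequalities up to multiplicative constants.

\section{Depth functions and conformal dimension}\label{sec:criterion}

In this section, $X\subset\C$ is a non-degenerate continuum. We first construct metrics on $X$ from combinatorial data, and then prove the criterion, Theorem \ref{thm:criterion}.

\subsection{Barriers and metrics}
Fix $r_0>0$ and put $r_n=100^{-n}r_0$. For each $n\ge0$, choose a maximal $r_n$-separated subset of $X$. Its points are the \emph{vertices of generation $n$}; vertices of different generations are regarded as different. For a vertex $v$ of generation $n$, we write $r_v=r_n$. For $x\in X$, let $v_n(x)$ be a nearest vertex of generation $n$, so that $|x-v_n(x)|<r_n$.

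A \emph{child} of $u$ is a vertex $v$ of the next generation with $|v-u|\le10r_u$. The number of children is bounded by an absolute constant.

A \emph{path} is a finite sequence of points of $X$. It \emph{crosses} $u$ if its first point is in $D(u,2r_u)$ and its last point is the only one outside $D(u,3r_u)$.

\begin{defn}[Barriers]
Let $L\ge1$ be an integer. A \emph{barrier of order $L$} for a vertex $u$ is a finite family of pairs $(v,\sigma)$, where $v$ is a vertex and
\[
|v-u|\le4r_u,\qquad 100^{-L}r_u\le r_v<r_u,\qquad 0<\sigma\le\tfrac12,
\]
with the following property. For each path that crosses $u$ with steps of length at most $100^{-L}r_u$, there is a subfamily such that
\begin{enumerate}
\item the path meets each of its disks $D(v,2r_v)$,
\item its disks $D(v,4r_v)$ are pairwise disjoint, and
\item its weights $\sigma$ add up to at least $1$.
\end{enumerate}
\end{defn}

Suppose that every vertex has been given a barrier of order $L$, and let $0<\theta\le\frac12$. There are two kinds of \emph{moves} from a vertex $u$. A \emph{default move} goes to a child of $u$ and has weight $\theta$. A \emph{barrier move} goes to $v$ and has weight $\sigma$, where $(v,\sigma)$ belongs to the barrier for $u$. The weight of a sequence of consecutive moves is the product of their weights.

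Let $\pi(v)$ be the largest weight of a sequence of moves from a vertex of generation $0$ to $v$. In generation $0$ we have $\pi=1$.

\begin{prop}\label{prop:metric}
There is a metric $d$ on $X$, quasi-symmetric to the Euclidean metric, such that the $d$-diameter of $X\cap D(v,r_v)$ is at most a constant times $\pi(v)$ for every vertex $v$.
\end{prop}
\begin{proof}
Constants in this proof may depend on $X$, $r_0$, $L$, and $\theta$.

\emph{Step 1: neighbors.} We claim that
\begin{equation}\label{eqn:Harnack}
\pi(v)\le\theta^{-L}\pi(v')\quad\text{if } r_v=r_{v'}\text{ and }|v-v'|\le20r_v.
\end{equation}
We use induction on the generation $n$. Let $u\to v$ be the last move of an optimal sequence for $v$. If it is a barrier move, then $|v'-u|\le5r_u$. Hence $v'$ is reached from $u$ by at most $L$ default moves, through the vertices nearest to $v'$. This gives $\pi(v')\ge\theta^L\pi(u)\ge\theta^L\pi(v)$. If it is a default move, put $u'=v_{n-1}(v')$. Then $|u-u'|\le20r_u$ and $v'$ is a child of $u'$. Hence $\pi(v)=\theta\pi(u)\le\theta^{1-L}\pi(u')\le\theta^{-L}\pi(v')$.

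\emph{Step 2: growth.} Put $\pi_n(x)=\pi(v_n(x))$. For $j\ge0$, we claim that
\begin{equation}\label{eqn:growth}
\theta^j\pi_n(x)\le\pi_{n+j}(x)\lesssim2^{-j/L}\pi_n(x).
\end{equation}
Default moves give the first inequality. For the second, take an optimal sequence ending at $v_{n+j}(x)$. Let $u$ be its last vertex of generation at most $n$. Then $u$ has generation greater than $n-L$, and $|u-x|\le12r_u$. So $\pi(u)\lesssim\pi_n(x)$ by \eqref{eqn:Harnack} and the first inequality. At least $j/L$ moves follow $u$, and each has weight at most $\frac12$.

For $x\ne y$, let $n$ be the largest integer with $|x-y|\le r_n$, or $n=0$ if $|x-y|>r_0$. Define
\[
q(x,y)=\max\{\pi_n(x),\pi_n(y)\},\qquad q(x,x)=0.
\]
By \eqref{eqn:Harnack} and \eqref{eqn:growth}, we have $q(x,y)/q(x,z)\le\eta(|x-y|/|x-z|)$ for some homeomorphism $\eta$. The \emph{cost} of a path is the sum of $q$ over its steps.

\emph{Step 3: crossing paths.} By \eqref{eqn:Harnack} and \eqref{eqn:growth}, there is $c>0$ such that $q(x,y)\ge c\,\pi(u)$ whenever $x\in D(u,3r_u)$ and $|x-y|>100^{-L}r_u$. We claim that every path crossing a vertex $u$ costs at least $c\,\pi(u)$, with the same $c$.

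We use induction on the number of steps, for all vertices at once. If some step is longer than $100^{-L}r_u$, there is nothing to prove. Otherwise, take a subfamily of the barrier as in the definition. For each of its members $(v,\sigma)$, the path meets $D(v,2r_v)$ and has diameter greater than $6r_v$. So it has a subpath in $D(v,4r_v)$ that crosses $v$, possibly after reversal. These subpaths are disjoint and there are at least two of them, so each has fewer steps than the whole path. Their total cost is at least $\sum c\,\pi(v)\ge\sum c\,\sigma\pi(u)\ge c\,\pi(u)$.

\emph{Step 4: the metric.} Let $d(x,y)$ be the infimum of the costs of paths from $x$ to $y$. With $n$ as in the definition of $q(x,y)$, each such path has an initial part that crosses $v_{n+2}(x)$. Hence $q\ge d\gtrsim q$. So $d$ is a metric quasi-symmetric to the Euclidean one. The diameter bound follows from \eqref{eqn:Harnack} and \eqref{eqn:growth}.
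\end{proof}

\subsection{A criterion for conformal dimension one}

\begin{defn}[Depth functions]
A \emph{depth function} for $X$ is a function $h$, defined on all disks in $\C$ of radius at most some $r_*>0$, with the following properties. If $D$ meets $X$, then $0\le h(D)<\infty$; otherwise $h(D)=-\infty$. There is $b>0$ such that
\begin{equation}\label{eqn:ascent}
h(D')\le h(D)+b\log(r/r')
\end{equation}
whenever $D'\subset D$ are disks of radii $r'$ and $r$.
\end{defn}

\begin{thm}\label{thm:criterion}
Let $h$ be a depth function for $X$, and let $C_0\ge0$. Suppose that for every $k>0$ there is $N\ge1$ with the following property. Each disk $D$ of radius $r\le r_*$ meeting $X$ contains a set $Z$ of at most $N$ points such that:
\begin{enumerate}
\item[(D1)] $h(D(z,t))\le h(D)+C_0$ for all $z\in Z$ and $t\le r/N$.
\item[(D2)] Every continuum $E\subset\frac12D$ with $\diam E\ge r/20$ either meets $Z$ or contains the center of a disk $D(w,t)\subset D$ with
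\[
t\ge\frac{\min\{\dist(w,Z),r\}}{N}\qquad\text{and}\qquad h(D(w,t))\le h(D)-k.
\]
\end{enumerate}
Then $\Cdim(X)=1$.
\end{thm}

The continua in (D2) need not lie in $X$. It is essential that $C_0$ does not depend on $k$.

\begin{proof}
Fix $p>1$. Put $C_*=C_0+20b$, and choose $k>C_*$ with
\begin{equation}\label{eqn:k}
\frac{2C_*}{k-C_*}<p-1.
\end{equation}
This determines $N$. Let $T\ge2$ be a large integer, and put $A=T^{2/(k-C_*)}$. Use the vertices defined by $r_0=r_*/20$, and write $h(v)=h(D(v,20r_v))$.

\emph{Step 1: the barriers.} Fix a vertex $u$. Let $r=20r_u$, and let $Z$ be the set provided for $D(u,r)$. Choose $i_0\ge2$, depending only on $N$, with $100^{-i_0}\le1/(4N)$. Put $\rho_i=100^{-i}r_u$ and $\tau=\rho_{i_0+T}$. The barrier consists of the vertices $v$ with $|v-u|\le4r_u$ and $r_v<r_u$ that are of one of two types.
\begin{enumerate}
\item[(I)] $r_v=\rho_i$ for some $i_0<i\le i_0+T$, and $\dist(v,Z)\le60r_v$. These have weight $1/T$.
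\item[(II)] $h(v)\le h(u)-k+C_*$, and both $\tau$ and $\min\{\dist(v,Z),r\}$ are at most $10^7Nr_v$. These have weight $1/2$.
\end{enumerate}
In each generation, the number of such vertices is bounded in terms of $N$. Hence there are at most $C(N)T$ of them in all. By (D1) and \eqref{eqn:ascent}, vertices of type (I) satisfy $h(v)\le h(u)+C_*$.

Choose $L$, depending only on $N$ and $T$, with $100^{-L}r_u\le\tau/(10^7N)$. Consider a path crossing $u$ with steps at most $100^{-L}r_u$. Join its consecutive points by segments to obtain a continuum $E\subset D(u,4r_u)$ with $\diam E>r_u$.

Suppose that $E$ comes within $\tau$ of some $z\in Z$. For each $i_0<i\le i_0+T$, the path has a point whose distance from $z$ is between $50\rho_i$ and $51\rho_i$. Take a nearest vertex $v$ with $r_v=\rho_i$. These $T$ vertices are of type (I), and their disks $D(v,4r_v)$ are disjoint.

Suppose instead that $\dist(E,Z)>\tau$. Let $D(w,t)$ be given by (D2), and choose $j$ with $10^{-6}t<r_j\le10^{-4}t$. The path has a point within $r_j$ of $w$, and a point whose distance from $w$ is between $20r_j$ and $21r_j$. Take vertices of generation $j$ nearest to these two points. Their disks $D(v,4r_v)$ are disjoint, and their disks $D(v,20r_v)$ lie in $D(w,t)$. By \eqref{eqn:ascent} and the lower bound on $t$, both are of type (II). Thus we have defined a barrier of order $L$.

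\emph{Step 2: the potential.} Summing over the barrier for $u$, we obtain
\[
\sum\sigma^pA^{h(v)-h(u)}\le C(N)\left(T^{1-p}A^{C_*}+TA^{C_*-k}\right).
\]
The second term in parentheses is $1/T$, and the first tends to zero as $T\to\infty$ by \eqref{eqn:k}. Fix $T$ so that the sum is at most $\frac14$ for every $u$.

Children $v$ of $u$ satisfy $h(v)\le h(u)+b\log100$. So we can choose $\theta$ such that the sum of $\theta^pA^{h(v)-h(u)}$ over the children of $u$ is also at most $\frac14$.

Now sum $(\text{weight})^pA^{h(\text{endpoint})}$ over all sequences of $j$ moves that start in generation $0$. By induction the result is $O(2^{-j})$. Since $h\ge0$ on vertices and $A\ge1$, we conclude that
\[
\sum_v\pi(v)^p<\infty.
\]
The disks $D(v,r_v)$ of each generation cover $X$. Hence $X$ has zero $p$-dimensional Hausdorff measure in the metric of Proposition \ref{prop:metric}. As $p>1$ was arbitrary, $\Cdim(X)=1$.
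\end{proof}

\section{Geometry of Feigenbaum maps}\label{sec:geometry}

In this section, we fix a Feigenbaum polynomial $f$ with Julia set $J$. We prove two uniform statements about it: Proposition \ref{prop:expansion} on expansion and Proposition \ref{prop:cuts} on cut points.

\subsection{Consequences of a priori bounds}\label{sec:bounds}
Let $f_n=f^{p_n}\colon U_n\to V_n$ be the $n^{th}$ renormalization around the critical point $0$. Let $J_n$ be its Julia set, $\ell_n=\diam J_n$, and $\alpha_n\in J_n$ its dividing fixed point. We have $J=J_0\supset J_1\supset\cdots$. Two different sets among $f^s(J_n)$, $0\le s<p_n$, have at most one common point \cite[Chapter 7]{McM94}.

The following facts are standard; see \cite[Chapters 4--8]{McM96} and \cite{AL08}. The domains can be chosen so that, for some $\kappa>0$ and $R\ge2$:
\begin{enumerate}
\item[(B1)] $U_n$ contains the $\kappa\ell_n$-neighborhood of $J_n$, and $V_n$ contains the $\kappa\ell_n$-neighborhood of $U_n$. Moreover, $V_n\subset D(0,R\ell_n)$.
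\item[(B2)] $\ell_{n+1}\ge\kappa\ell_n$, and $\ell_{n+k}/\ell_n\to0$ as $k\to\infty$, uniformly in $n$.
\item[(B3)] (Unbranched bounds.) If $f^s(0)\in V_n$, then $p_n$ divides $s$.
\item[(B4)] (Hairiness.) For all $\epsilon,R'>0$ and all sufficiently large $k$, the following holds for every $n\ge k$. Each point of $D(0,R'\ell_n)$ is within $\epsilon\ell_n$ of $J_{n-k}$.
\end{enumerate}
Property (B4) is the uniform form of McMullen's theorem that the small Julia sets of a bi-infinite tower are dense in the plane.

Let $\K$ be the closure of the set of rescaled quadratic-like maps $z\mapsto f_m(\ell_mz)/\ell_m$, $m\ge0$. The set $\K$ is compact. Each $g\in\K$ is infinitely renormalizable and satisfies (B1)--(B3) with the same constants. When we discuss $g$, the symbols $p_n,U_n,V_n,J_n,\ell_n,\alpha_n$ refer to its renormalizations $g_n$. For fixed $n$, the period $p_n$ is locally constant on $\K$, and $g_n$, $J_n$, and $\alpha_n$ vary continuously.

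All periodic points of $g\in\K$ are repelling, and its critical point is not preperiodic. Its filled Julia set equals $J(g)$ and is a dendrite, by straightening \cite{DH} and local connectivity \cite{Jiang}.

We also use the renormalizable case of Yoccoz's theorem \cite{Hub,Mil}. It says that a nest of puzzle pieces, formed by the rays landing at the iterated preimages of $\alpha_0$, shrinks to a point unless its intersection is eventually mapped into $J_1$. A subcontinuum of $J(g)$ that contains no such preimage lies in a single nest. Applying this successively to $g_0,\dots,g_{n-1}$ gives the following form.

\begin{thm}[Yoccoz]\label{thm:Yoccoz}
Let $g\in\K$, and let $E\subset J(g)$ be a non-degenerate continuum. Suppose that no point of $E$ is eventually mapped to one of $\alpha_0,\dots,\alpha_{n-1}$. Then some iterate of $g$ maps $E$ into $J_n$.
\end{thm}

\subsection{Landing maps}
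By (B1) and (B2), we can fix $n_*\ge1$ such that $\overline{V_{n+i}}\subset U_n$ for all $n\ge0$ and $i\ge n_*$.

\begin{lem}\label{lem:landing}
Let $g\in\K$ and $n\ge n_*$. Let $E\subset J(g)$ be a point or a continuum, and suppose that $j\ge0$ is the least integer with $g^j(E)\subset J_n$. Then $g^{j}$ has a univalent inverse branch $\phi\colon V_n\to\C$ with $E\subset\phi(J_n)$.
\end{lem}
\begin{proof}
Let $W_s$ be the component of $g^{-(j-s)}(V_n)$ that contains $g^s(E)$. It suffices to show that $0\notin W_s$ for $s<j$. If $0\in W_s$, then $j-s=ep_n$ for some $e$ by (B3), and so $W_s=g_n^{-e}(V_n)$. Then $g^s(E)\subset g_n^{-e}(J_n)=J_n$, contrary to the choice of $j$.
\end{proof}

\begin{lem}\label{lem:small}
For all $\epsilon,R'>0$, there is $i\ge1$ with the following property. Let $g\in\K$ and $n\ge0$. If a continuum $E\subset J(g)$ meets $\overline{D(0,R'\ell_n)}$ and is mapped into $J_{n+i}$ by an iterate of $g$, then $\diam E<\epsilon\ell_n$.
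\end{lem}
\begin{proof}
By (B2), after changing $\epsilon$ and $R'$ we may assume that $n\ge n_*$. Let $E$ be non-degenerate. Put $i=Sn_*$, and $n_s=n+sn_*$ for $0\le s\le S$. Let $j_s$ be the first time that $E$ lands in $J_{n_s}$, and let $\phi_s$ be the branch given by Lemma \ref{lem:landing}.

The non-degenerate continuum $g^{j_{s+1}}(E)$ lies in both $J_{n_s}$ and $g^{j_{s+1}-j_s}(J_{n_s})$. Hence $p_{n_s}$ divides $j_{s+1}-j_s$. It follows that $\phi_{s+1}(V_{n_{s+1}})$ is the $\phi_s$-image of a pull-back of $V_{n_{s+1}}$ by an iterate of $g_{n_s}$. In particular, it lies in $\phi_s(U_{n_s})$.

So the annuli $\phi_s(V_{n_s}\setminus\overline{U_{n_s}})$ are disjoint, surround $E$, and lie in $\phi_0(V_n)$. By (B1), their moduli are bounded below. By the Gr\"otzsch inequality, $\phi_0(V_n)$ contains the $(M\diam E)$-neighborhood of $E$, where $M\to\infty$ as $S\to\infty$.

If $\diam E\ge\epsilon\ell_n$ and $S$ is large, then $\phi_0(V_n)\supset\overline{V_n}$. So $j_0>0$, and $g^{j_0}$ maps $\phi_0(V_n)$ compactly into itself. This produces an attracting cycle, which is impossible.
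\end{proof}

\subsection{Expansion}

\begin{lem}\label{lem:pointwise}
For all $g\in\K$, $y\in J(g)$, and $M>0$, there are $j,n\ge0$ with $g^j(y)\in J_n$ and $|(g^j)'(y)|>M\ell_n$.
\end{lem}
\begin{proof}
Suppose first that the orbit of $y$ enters every $J_n$. Let $j$ be the first landing time in $J_n$, and let $\phi$ be given by Lemma \ref{lem:landing}. By (B1) and Koebe's theorem, $\diam\phi(J_n)\asymp\ell_n/|(g^j)'(y)|$. This tends to zero as $n\to\infty$ by Lemma \ref{lem:small}.

Suppose now that the orbit avoids $J_n$ for some $n\ge n_*$. Let $P$ be the closure of the critical orbit. We claim that $\dist(g^j(y),P)$ does not tend to zero. Assume that it does. Each point of $P$ enters $J_n$ within $p_n$ steps, so arbitrarily late iterates of $y$ come arbitrarily close to $J_n$. The $g_n$-image of such an iterate lies well inside $V_n$ and is very close to $P$. By (B3), $P\cap V_n\subset J_n$, so this image is again very close to $J_n$. By induction, some iterate of $y$ never leaves $U_n$ under $g_n$. It therefore lies in $J_n$, a contradiction.

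Hence, for infinitely many $j$, the inverse branch of $g^j$ sending $g^j(y)$ to $y$ is univalent on a disk of fixed radius. If $|(g^j)'(y)|$ were bounded for these $j$, then by Koebe's theorem a neighborhood of $y$ would never escape. This is impossible, since the filled Julia set has empty interior. So the conclusion holds with $n=0$.
\end{proof}

We return to the polynomial $f$. We say that an iterate $F=f^j$, $j\ge0$, \emph{carries $z$ to level $n$ with radius $\delta$} if $|F(z)|\le R\ell_n$ and $F$ has a univalent inverse branch on $D(F(z),\delta\ell_n)$ that sends $F(z)$ to $z$.

\begin{lem}\label{lem:escape}
There is $\delta_0>0$ such that every $z\in U_m\setminus J_m$ is carried to level $m$ with radius $\delta_0$ by an iterate $F$ satisfying
\[
|F'(z)|\asymp\frac{\ell_m}{\dist(z,J_m)}.
\]
The constants do not depend on $m$ or $z$.
\end{lem}
\begin{proof}
Let $j$ be the last time that the $f_m$-orbit of $z$ is in $U_m$. Put $F=f_m^j$, $y=F(z)$, and $d=\dist(z,J_m)$. Since $f_m(y)\notin U_m$, property (B1) gives $D(y,\delta_0\ell_m)\subset V_m\setminus J_m$ for a uniform $\delta_0$. The map
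\[
F\colon f_m^{-j}(V_m)\setminus J_m\to V_m\setminus J_m
\]
is a covering. So the inverse branch exists and its image avoids $J_m$. Koebe's theorem gives $|F'(z)|\gtrsim\ell_m/d$.

By (B1), the harmonic measure of $J_m$ in $V_m\setminus J_m$, seen from $y$, is bounded below. The harmonic measure of $J_m$ in $f_m^{-j}(V_m)\setminus J_m$, seen from $z$, is the same number. The outer boundary of this annulus is a continuum surrounding $J_m$. By Beurling's estimate, its distance from $z$ is therefore at least $cd$ for a uniform $c>0$. Thus $F$ maps $D(z,cd)$ into $D(0,R\ell_m)$, and Cauchy's estimate gives $|F'(z)|\lesssim\ell_m/d$.
\end{proof}

\begin{prop}\label{prop:expansion}
There are $\delta_1>0$ and $C_1\ge100$ with the following property. For all $n\ge0$, every $y\in J\cap D(0,2R\ell_n)$ is carried to some level $n'\le n+C_1$ with radius $\delta_1$ by an iterate $F$ satisfying
\[
100\le|F'(y)|\frac{\ell_n}{\ell_{n'}}\le C_1.
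\]
\end{prop}
\begin{proof}
Fix a large $k$, and put $m=\max\{n-k,0\}$. If $m=0$, then $y\in J_m$. If $m>0$, then $y\in U_m$ by (B1) and (B2), and $\dist(y,J_m)/\ell_n$ is small by (B4). We choose $k$ so that, whenever $y\notin J_m$, the iterate of Lemma \ref{lem:escape} satisfies $|F'(y)|\ell_n/\ell_m\ge100$.

It suffices to show that every sequence of pairs $(n,y)$ has a subsequence along which the conclusion holds with fixed constants. If $\dist(y,J_m)/\ell_m$ is bounded below along a subsequence, we use Lemma \ref{lem:escape} with $n'=m$.

Otherwise, rescale by $\ell_m$ and pass to a subsequence along which $f_m$ converges to $g\in\K$ and $y$ converges to a point of $J(g)$. Apply Lemma \ref{lem:pointwise} to this point with $M=200\kappa^{-k}$. It gives an iterate $g^j$ and a level $s$. The map $g^j$ is locally univalent at the point, and $\ell_n\ge\kappa^k\ell_m$. So $F=f_m^j$ and $n'=m+s$ have the required properties for all late terms of the subsequence, with fixed constants.
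\end{proof}

\subsection{Cut points}

\begin{prop}\label{prop:cuts}
For every $\epsilon>0$, there is $i\ge1$ such that for every $k\ge0$ there is $N\ge1$ with the following property. Let $0\le m\le n\le m+k$, and put
\[
Z=\left\{z\in J_m: f_m^j(z)\in\{\alpha_m,\dots,\alpha_{n+i-1}\}\text{ for some }0\le j\le N\right\}.
\]
Then every continuum $E\subset D(0,2R\ell_n)$ with $\diam E\ge\epsilon\ell_n$ contains a point $w$ with
\[
\dist(w,J_m)\ge\frac1N\dist(w,Z).
\]
\end{prop}
\begin{proof}
Take $i$ from Lemma \ref{lem:small}, applied to $\epsilon/2$ and $2R$. Suppose that for some $k$, the statement fails for every $N$, with data $m_N$, $n_N$, $Z_N$, $E_N$. Rescale by $\ell_{m_N}$, and let $g^{(N)}$ be the rescaled map $f_{m_N}$. Along a subsequence, $n_N-m_N$ is a constant $s$, the maps $g^{(N)}$ converge to some $g\in\K$, and $E_N$ converges to a continuum $E$ in the Hausdorff metric. The failure of the inequality implies that $E\subset J(g)$. With $\ell_s$ referring to $g$, we have $E\subset\overline{D(0,2R\ell_s)}$ and $\diam E\ge\epsilon\ell_s$.

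Since $J(g)$ is a dendrite, $E$ contains an arc $[a,a']$ with $|a-a'|\ge\epsilon\ell_s$. Choose a closed subarc of its interior with diameter at least $\epsilon\ell_s/2$. By Lemma \ref{lem:small}, no iterate maps this subarc into $J_{s+i}$. By Theorem \ref{thm:Yoccoz}, it contains a point $z$ that some iterate $g^j$ maps to one of $\alpha_0,\dots,\alpha_{s+i-1}$.

The point $z$ separates $a$ from $a'$ in $J(g)$. So two external rays landing at $z$, defined by straightening, can be closed up by an equipotential arc to form a Jordan curve $\gamma$ that separates $a$ from $a'$. We have $\gamma\cap J(g)=\{z\}$.

The map $g^j$ is locally univalent at $z$, and $g^j(z)$ is a repelling periodic point. Let $p$ be a common period of the rays landing at $g^j(z)$. Near $z$, define $\psi=g^{-j}\circ g^{-p}\circ g^j$, using the branches for which $\psi(z)=z$. This is a conformal contraction. It preserves $J(g)$ and its complement, and it maps each of the two ends of $\gamma$ at $z$ into itself.

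For large $N$, the same formula defines contractions $\psi_N\to\psi$ for $g^{(N)}$. Their fixed points $z_N\to z$ belong to $Z_N$, and they preserve $J(g^{(N)})$ and its complement on a fixed neighborhood of $z$. On each end of $\gamma$, take a short fundamental segment from a point $x$ to $\psi(x)$. Perturb it to end at $\psi_N(x)$, and replace the rest of that end by its images under the iterates of $\psi_N$. This gives closed curves $\gamma_N$ through $z_N$ that converge uniformly to $\gamma$.

The fundamental segments and the unchanged part of $\gamma$ stay a definite distance from $J(g^{(N)})$. The iterates of $\psi_N$ have uniformly bounded distortion. Hence there is $c>0$, independent of $N$, with
\[
\dist(w,J(g^{(N)}))\ge c\,|w-z_N|\qquad\text{for all } w\in\gamma_N.
\]
For large $N$, the continuum $E_N$ has points near $a$ and near $a'$, around which $\gamma_N$ has different winding numbers. So $E_N$ meets $\gamma_N$. This contradicts the choice of $E_N$ once $N>1/c$.
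\end{proof}

\section{Conformal dimension of Feigenbaum Julia sets}\label{sec:proof}

We now construct a depth function for $J$ and verify the hypotheses of Theorem \ref{thm:criterion}.

\subsection{Charts and depth}
By compactness of $\K$, the multipliers of the points $\alpha_n$ have absolute values in a fixed interval $[1+1/C_2,C_2]$. There is also $\delta_2>0$ such that, for all $n$, the branch of $f_n^{-1}$ fixing $\alpha_n$ is a uniform contraction of $D(\alpha_n,\delta_2\ell_n)$. Put
\[
\delta=\tfrac12\min\{\delta_0,\delta_1,\delta_2,1\}.
\]

\begin{defn}[Charts]
A \emph{chart of level $n$ at $x$} is an iterate $F$ that carries $x$ to level $n$ with radius $\delta$. Its \emph{scale} is $s=\delta\ell_n/|F'(x)|$. It \emph{covers} a disk $D$ if $D\subset D(x,s/100)$.
\end{defn}

By Koebe's theorems, $F$ is univalent on $D(x,s/4)$, and
\begin{equation}\label{eqn:Koebe}
\left|\frac{F'}{F'(x)}-1\right|\le\frac12\quad\text{on } D(x,s/100).
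\end{equation}
In particular, $F$ maps $D(x,s/100)$ into $D(F(x),\delta\ell_n/50)\subset D(0,2R\ell_n)$.

\begin{lem}\label{lem:compose}
Let $F$ be a chart of level $n$ and scale $s$ at $x$, and let $x'\in D(x,s/100)$. Suppose that $G$ carries $F(x')$ to level $n'$ with radius $2\delta$, and that
\[
M:=|G'(F(x'))|\,\ell_n/\ell_{n'}\ge10.
\]
Then $G\circ F$ is a chart of level $n'$ at $x'$, with scale between $s/(2M)$ and $2s/M$.
\end{lem}
\begin{proof}
By Koebe's theorem, the branch of $G^{-1}$ maps the disk of radius $\delta\ell_{n'}$ into $D(F(x'),4\delta\ell_n/M)$. This disk lies in the domain of $F^{-1}$. The bounds on the scale follow from \eqref{eqn:Koebe}.
\end{proof}

Put $b=C_1$ and $r_*=\delta\ell_0/200$. For a disk $D$ of radius $r\le r_*$ that meets $J$, define
\[
h(D)=\inf\left\{n+b\log(s/r):\text{ a chart of level $n$ and scale $s$ covers } D\right\}.
\]
The identity is a chart of level $0$ at any point of $D\cap J$, and it covers $D$. So $0\le h(D)<\infty$. For disks that miss $J$, put $h=-\infty$. A chart that covers $D$ covers all subdisks of $D$, so $h$ is a depth function.

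\begin{lem}\label{lem:optimal}
Every disk $D$ of radius $r\le r_*$ that meets $J$ is covered by a chart of level $n\le h(D)$ and scale $s\le400C_1r$.
\end{lem}
\begin{proof}
Choose a covering chart with $n+b\log(s/r)<h(D)+1$. Since $s\ge100r$, we have $n\le h(D)$. Pick $x'\in D\cap J$. Proposition \ref{prop:expansion} and Lemma \ref{lem:compose} give a chart at $x'$ of level at most $n+C_1$ and scale $s'\in[s/(2C_1),s/50]$.

If $s>400C_1r$, then $s'>200r$, so the new chart also covers $D$. Its value in the definition of $h(D)$ is smaller than the old one by at least $b\log50-C_1>1$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{theorem:main}}
Let $D$ be a disk of radius $r\le r_*$ meeting $J$. Take a chart $F$ of level $n\le h(D)$ from Lemma \ref{lem:optimal}. By \eqref{eqn:Koebe},
\begin{equation}\label{eqn:bilip}
|F(x)-F(x')|\asymp\frac{\ell_n}{r}|x-x'|\qquad\text{for } x,x'\in D.
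\end{equation}
Here and below, the implicit constants depend only on $f$. So there is $\epsilon>0$, depending only on $f$, such that $F$ maps subsets of $D$ with diameter at least $r/20$ to sets with diameter at least $\epsilon\ell_n$. Let $i$ be given by Proposition \ref{prop:cuts} for this $\epsilon$, and put
\[
C_0=i+b\log(100C_2).
\]

Now let $k>0$ be given. Choose a large integer $k'\ge k+b\log100$, independent of $D$; how large is specified below. Put $m=\max\{n-k',0\}$. Let $N'$ and $Z'$ be the number and the set given by Proposition \ref{prop:cuts} for $k'$, $m$, and $n$. Define
\[
Z=D\cap F^{-1}(Z').
\]
The number of points of $Z$ is at most $(k'+i)2^{N'+1}$.

\emph{Verification of (D1).} Let $z\in Z$. Then $f_m^j(F(z))=\alpha_{n'}$ for some $j\le N'$ and $m\le n'<n+i$. No map in $\K$ has a preperiodic critical point. By compactness, $|(f_m^j)'(F(z))|$ is therefore bounded above and below in terms of $k'$ and $N'$. For the same reason, the corresponding inverse branch is defined on $D(\alpha_{n'},c\ell_n)$ for some $c=c(k',N')>0$.

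Precompose this branch with the powers of the contraction at $\alpha_{n'}$. For all $e\ge e_0$, where $e_0$ depends only on $k'$ and $N'$, we find that $f_{n'}^e\circ f_m^j$ carries $F(z)$ to level $n'$ with radius $2\delta$ and satisfies the hypothesis of Lemma \ref{lem:compose}. We obtain charts of level $n'$ at $z$. Their scales form a decreasing geometric sequence with ratio at least $1/C_2$, and the first scale is at least $c'r$ for some $c'=c'(k',N')>0$.

For every $t\le c'r/100$, one of these charts has scale in $[100t,100C_2t]$, and so it covers $D(z,t)$. Hence
\[
h(D(z,t))\le n'+b\log(100C_2)\le h(D)+C_0.
\]

\emph{Verification of (D2).} Let $E\subset\frac12D$ be a continuum with $\diam E\ge r/20$ that misses $Z$. Apply Proposition \ref{prop:cuts} to $F(E)$. It gives $w\in E$ such that $d=\dist(F(w),J_m)$ satisfies
\begin{equation}\label{eqn:distance}
d\ge\frac{\dist(F(w),Z')}{N'}\gtrsim\frac{\ell_n}{N'r}\min\{\dist(w,Z),r\}>0.
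\end{equation}
The second inequality follows from \eqref{eqn:bilip}, since $F(D)$ contains a disk about $F(w)$ of radius comparable to $\ell_n$.

Suppose that $m=0$. Then $J_m=J$, which is completely invariant. So for some $t\asymp\min\{dr/\ell_n,r\}$, the disk $D(w,t)$ lies in $D$ and misses $J$. Its depth is $-\infty$.

Suppose that $m>0$, so that $m=n-k'$. For large $k'$, we have $F(w)\in U_m$. By (B4), the ratio $d/\ell_n$ is as small as we wish. Lemma \ref{lem:escape} carries $F(w)$ to level $m$, and the corresponding number $M$ in Lemma \ref{lem:compose} is comparable to $\ell_n/d$. We thus obtain a chart of level $m$ at $w$ with scale $s_w\asymp dr/\ell_n$. Put $t=s_w/100$. We choose $k'$ large enough that $M\ge10$ and $t\le r/2$ always hold. Then $D(w,t)\subset D$, and
\[
h(D(w,t))\le m+b\log100\le h(D)-k.
\]

In both cases, \eqref{eqn:distance} gives $t\gtrsim\min\{\dist(w,Z),r\}/N'$. So (D1) and (D2) hold for some $N$ that depends only on $f$ and $k$. Theorem \ref{thm:criterion} gives $\Cdim(J)=1$.

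Finally, (B2) and (B4) show that $J/\ell_n$ converges to $\C$. Thus $\C$ is a weak tangent of $J$. For uniformly perfect spaces, $\ARC$ equals the conformal Assouad dimension, which does not increase under passage to weak tangents \cite[Chapters 2 and 6]{MT}. Hence $\ARC(J)\ge2$. The reverse inequality holds for every planar continuum \cite[Corollary 14.17]{Hei}.\hfill$\Box$

\section{Degenerate surface groups}\label{sec:Klein}

In this section, we prove Theorem \ref{theorem:Klein}. We first give a lower bound for sets that contain deep continua at every place and scale, and then find such continua in $\Lambda$.

\subsection{Deep continua}

\begin{defn}
A non-degenerate continuum $X\subset\C$ has \emph{deep continua with exponent $\gamma>0$} if there are $K,r_*>0$ with the following property. For all $x\in X$ and $r\le r_*$, there is a continuum $I\subset X\cap D(x,r/2)$ with $\diam I\ge r/K$ such that
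\[
\dist(w,X)\le Kt\,(t/r)^\gamma\qquad\text{for all } z\in I,\ 0<t\le r,\ w\in D(z,t).
\]
\end{defn}

The next proof uses the classical length--area argument twice; compare \cite{Pan} and \cite[Chapter 4]{MT}.

\begin{prop}\label{prop:deep}
If $X$ has deep continua with exponent $\gamma$, then
\[
\Cdim(X)\ge\frac{2+2\gamma}{2+\gamma}>1.
\]
\end{prop}
\begin{proof}
Let $\Phi$ be a quasi-symmetric map on $X$, and fix $1<p<(2+2\gamma)/(2+\gamma)$. For $x\in X$, put $\Delta(x,r)=\diam\Phi(X\cap D(x,r))$. This quantity changes by a bounded factor when $r$ changes by a bounded factor or $x$ moves by $O(r)$. Moreover, $\Delta(x,|x-y|)$ is comparable to the distance between $\Phi(x)$ and $\Phi(y)$. The constants may depend on $\Phi$, but not on the small number $\tau$ chosen below.

Given $D(x,r)$, take $I$ as in the definition, and put $t=\tau r$. Let $\{z_i\}$ be a maximal $4t$-separated subset of $I$. It has $O(\tau^{-2})$ points. Since $I$ is connected, $\sum_i\Delta(z_i,t)\gtrsim\Delta(x,r)$. By H\"older's inequality,
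\[
\sum_i\Delta(z_i,t)^p\gtrsim\tau^{2(p-1)}\Delta(x,r)^p.
\]

Put $\rho=K\tau^\gamma t$. In each disk $D(z_i,t/2)$, take an $M\times M$ square grid of mesh $10\rho$, with $M\asymp\tau^{-\gamma}$. Move each grid point by at most $\rho$ to a point $y\in X$. Along each row, the triangle inequality gives $\sum\Delta(y,\rho)\gtrsim\Delta(z_i,t)$. Apply H\"older's inequality in each row, and sum over the rows and over $i$. We obtain
\[
\sum_y\Delta(y,\rho)^p\gtrsim\tau^{2(p-1)-\gamma(2-p)}\Delta(x,r)^p.
\]
The exponent of $\tau$ is negative. Fix $\tau$ so small that $\sum_y\Delta(y,\rho)^p\ge\Delta(x,r)^p$ for all $x$ and $r$. The disks $D(y,\rho)$ are compactly contained in $D(x,r)$, and their mutual distances are at least $\rho$.

Iterating this construction gives a Cantor set $Y\subset X$. Define a probability measure $\mu$ on $Y$ by dividing the mass of each disk among its subdisks in proportion to $\Delta^p$. Every disk $D$ of the construction then has $\mu(D)\lesssim\Delta(D)^p$. In particular, $\mu$ has no atoms.

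Let $S\subset Y$ have at least two points, and let $D$ be the smallest disk of the construction that contains it. Then $S$ meets two subdisks of $D$. Now that $\tau$ is fixed, this gives $\diam\Phi(S)\gtrsim\Delta(D)$, and hence $\mu(S)\lesssim(\diam\Phi(S))^p$. By the mass distribution principle, $\Phi(X)$ has Hausdorff dimension at least $p$.
\end{proof}

\subsection{Proof of Theorem \ref{theorem:Klein}}
Normalize so that $\Lambda\subset\C$, and use the upper half-space model of $\mathbb{H}^3$. The set $\Lambda$ is a continuum. Let $\mathcal{C}$ be its convex hull.

We use Minsky's model for ends of bounded geometry \cite{Min}; see also \cite{CT} for the fibered case. There is a singular flat structure $dx^2+dy^2$ on the surface $S$, given by a quadratic differential, with the following property. Equip $\widetilde S\times[0,\infty)$ with the metric
\[
e^{2t}dx^2+e^{-2t}dy^2+dt^2.
\]
Then there is a quasi-isometry $\Psi$ from this space to $\mathcal{C}$, and $\Psi(\widetilde S\times\{0\})$ is at bounded Hausdorff distance from $\partial\mathcal{C}$.

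The coordinate $t$ is $1$-Lipschitz, so the vertical rays $t\mapsto(a,t)$ are geodesics. Their $\Psi$-images are uniform quasi-geodesics, and their distance from $\partial\mathcal{C}$ grows at a uniform linear rate. Let $e(a)\in\Lambda$ be the endpoint of the image ray. Vertical rays through nearby points stay close for a long time, so $e$ is continuous.

Let $\xi\in\Lambda$, and let $r$ be small. Since $\Lambda$ is connected, the point $o=(\xi,r)\in\mathbb{H}^3$ is within bounded distance of $\mathcal{C}$. Hence it is within bounded distance of some $\Psi(a_0,t_0)$. Take a horizontal geodesic segment $[a_0,a_1]\subset\widetilde S$ of length $1$ in the flat metric at time $t_0$. Put $I_0=e([a_0,a_1])$, which is a continuum in $\Lambda$.

We claim that the visual diameter of $I_0$ from $o$ is bounded below. The flat distance from $a_0$ to $a_1$ at time $t\ge t_0$ is $e^{t-t_0}$. A path of length $L$ from $(a_0,t)$ to $(a_1,t)$ projects to a path of length at most $Le^L$ at time $t$. So $Le^L\ge e^{t-t_0}$. The two vertical rays therefore diverge at a uniform rate. Since $t$ is $1$-Lipschitz, this remains true if we compare them at different times. The claim follows from the stability of quasi-geodesics.

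Consequently, $I_0$ has a subcontinuum $I$ of definite visual diameter at a definite visual distance from $\infty$. That is, $I\subset D(\xi,Kr)$ and $\diam I\ge r/K$ for a uniform $K$.

For $z\in I$, the hyperbolic geodesic from $(z,r)$ down to $z$ stays within bounded distance of the image of a vertical ray starting at time $t_0$. So there are uniform constants $\gamma,K'>0$ such that, for $0<\lambda\le r$,
\[
\dist_{\mathbb{H}^3}\left((z,\lambda),\mathbb{H}^3\setminus\mathcal{C}\right)\ge\gamma\log(r/\lambda)-K'.
\]
Suppose that $w\in D(z,\lambda)$ and that $D(w,\rho)$ misses $\Lambda$, where $\rho\le\lambda$. The open half-space over this disk misses $\mathcal{C}$. Its distance from $(z,\lambda)$ is at most $\log(\lambda/\rho)+O(1)$. Hence $\rho\lesssim\lambda(\lambda/r)^\gamma$.

After replacing $r$ by a fixed multiple, this says that $\Lambda$ has deep continua with exponent $\gamma$. Proposition \ref{prop:deep} completes the proof.\hfill$\Box$

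\subsection{Notes on the remaining cases}
Bounded type enters the proof of Theorem \ref{theorem:main} through the facts in Section \ref{sec:bounds}. Our argument does not cover unbounded combinatorics, where limits of renormalizations can have parabolic points. For the groups in Theorem \ref{theorem:Klein}, the limit set has Hausdorff dimension two \cite{BJ}. We have not determined whether its conformal dimension is less than two.

\end{document}
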